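\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathbf X}\newcommand{\F}{\mathbf F}
\newcommand{\x}{\boldsymbol x}\newcommand{\y}{\boldsymbol y}
\newcommand{\bxi}{\boldsymbol\xi}\newcommand{\bth}{\boldsymbol\theta}\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\dif}{\mathrm d}\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}\newcommand{\p}{\partial}
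\allowdisplaybreaks

\title{\textbf{Weak well-posedness and heat kernel estimates for kinetic Volterra SDEs with low regularity coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study kinetic SDEs in which the noise acts through a fractional kernel of arbitrary order $H>0$. We prove uniqueness in law when the diffusion coefficient is non-degenerate and H\"older continuous with any positive exponent, and the drift is H\"older continuous above the thresholds given by scaling. Whenever these thresholds are positive, they cannot be lowered. We also obtain two-sided Gaussian bounds and regularity estimates for the density. The results cover multidimensional stochastic Volterra equations and SDEs driven by fractional Brownian motion.
\end{abstract}

\section{Introduction}
\subsection{Statement of the problem}

Fix $H>0$ and let $K(t)=t^{H-1/2}/\Gamma(H+\frac12)$ for $t>0$. We consider the following system for $\X=(X^1,X^2)\in\R^{2d}$:
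\begin{equation}\label{SDE}
\left\{\begin{aligned}
X^1_t&=\xi^1(t)+\int_0^tK(t-u)\big(b(u,\X_u)\dif u+\sigma(u,\X_u)\dif W_u\big)+\int_0^tF_1(u,\X_u)\dif u,\\
X^2_t&=\xi^2+\int_0^tF_2(u,\X_u)\dif u .
\end{aligned}\right.
\end{equation}
The datum $\bxi=(\xi^1,\xi^2)$ consists of a continuous curve and a point of $\R^d$. A weak solution is a continuous adapted process $\X$ satisfying \eqref{SDE} on some filtered probability space that carries a $d$-dimensional Brownian motion $W$. We ask under which conditions its law is unique, and whether its density satisfies Aronson-type bounds.

\medskip\noindent\textbf{Related models.}
For $H=\frac12$ and constant $\xi^1$, \eqref{SDE} is the kinetic SDE of Chaudru de Raynal, Menozzi, Pesce and Zhang \cite{CMPZ}, whose work is our starting point. For general $H$ it describes a particle whose velocity has memory. If $F_2(t,\x)=x_1$ and the other coefficients do not depend on $x_2$, the first line is the stochastic Volterra equation
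\begin{equation}\label{SVE}
X_t=\xi(t)+\int_0^tK(t-u)\big(b(u,X_u)\dif u+\sigma(u,X_u)\dif W_u\big)+\int_0^tF_1(u,X_u)\dif u .
\end{equation}
With $F_1=0$ and $H<\frac12$, this is the basic equation of rough volatility. With $b=0$ and constant $\sigma$, it is the standard model for regularization by fractional noise.

\medskip\noindent\textbf{Gaussian case and scaling.}
Let $\sigma$ be the identity, $b=F_1=0$ and $F_2=x_1$. Then $\X_t$ is Gaussian, and its components fluctuate at the scales $t^{H_1}$ and $t^{H_2}$, where
$$
H_1=H,\qquad H_2=H+1,\qquad \T_t=\begin{pmatrix}t^{H_1}\mathbb I_{d\times d}&0\\0&t^{H_2}\mathbb I_{d\times d}\end{pmatrix}.
$$
A drift that is $\beta$-H\"older in the $i$-th variable adds a fluctuation of order $t^{1+\beta H_i}$ to the $i$-th component. This is negligible in small time exactly when $\beta>1-1/H_i$. For $H=\frac12$ and $i=2$ one finds the known threshold $\frac13$. Scaling puts no restriction on the H\"older exponent of $\sigma$.

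\medskip\noindent\textbf{Available results.}
In the Markovian case these predictions are theorems. The non-degenerate theory is in \cite{SV}. For kinetic systems and chains, weak uniqueness above the scaling thresholds, and its failure below them, are proved in \cite{C,CM}. Two-sided density estimates are in \cite{DM,CMPZ}; see also \cite{MP} for distributional drifts. These proofs rely on a finite-dimensional Kolmogorov equation. No such equation is available for \eqref{SDE} unless $H-\frac12$ is an integer.

For Volterra equations, weak existence is well understood \cite{ACLP}, and uniqueness in law holds for affine coefficients \cite{ALP}. For H\"older diffusion coefficients, pathwise uniqueness is proved in dimension one in \cite{MS}. Weak uniqueness with non-degenerate noise is proved by Hamaguchi \cite{Ham}, through a generalized coupling related to \cite{KS}. These results need the H\"older exponent to exceed a positive threshold. Recently Han \cite{Han} removed the corresponding restriction for a different equation, the scalar stochastic heat equation on the circle.

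For additive fractional noise, strong well-posedness holds for drifts of regularity $\beta>1-1/(2H)$ \cite{NO,CG,G,GG}; see \cite{HR} on the sharpness of this regime. Butkovsky and Mytnik \cite{BM} prove weak uniqueness below it, for distributional drifts and $H\le\frac12$. Outside the Markovian cases, we know of no uniqueness result for \eqref{SVE} that allows every H\"older exponent of $\sigma$, nor of one that reaches the threshold $1-1/H$ for $H>1$.

\medskip\noindent\textbf{Objective and strategy.}
We confirm the predictions of scaling for H\"older coefficients and every $H>0$. As in \cite{VZ}, we regard an expectation $U$ as a function of the curve that summarizes the influence of the past on the future. The central estimate says that changing this curve by $\rho^H$ on a time window of length $\rho$ changes $U$ by at most $C\rho^{1+c}$.

The proof combines two facts. First, by Girsanov's theorem, $U$ has bounded derivatives of all orders in smooth directions, whatever the regularity of the coefficients. By interpolation, a bound on the oscillation of $U$ therefore passes to its first two derivatives with an arbitrarily small loss. Second, we cut the error made by freezing the coefficients into dyadic pieces in time. The distant pieces are smooth and centered, so they contribute only at second order. Together these facts improve the exponent in the oscillation bound, and we iterate in the manner of Campanato.

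Several ingredients are borrowed. Freezing along a deterministic flow and the associated control problem come from \cite{DM,CMPZ}. Interpolation between closeness and smoothness appears, for densities, in \cite{BC}. Our density bounds refine the one-step approximation of \cite{FP,DR}.

The main results are stated in Section \ref{MR}, and Section \ref{PREL} collects the tools. Section \ref{SMOOTH} proves the oscillation estimate for Lipschitz coefficients, with constants that do not involve the Lipschitz norms. Section \ref{DENS} treats the density, and Section \ref{PROOF} concludes.

\subsection{Statement of main results}\label{MR}

For $\x=(x_1,x_2)\in\R^{2d}$ let $|\x|_{\bf d}=|x_1|+|x_2|^{H/(H+1)}$. All coefficients are Borel, $\sigma$ is a $d\times d$ matrix, and $\F=(F_1,F_2)$. The following bounds are required for all values of the variables.

\begin{itemize}
\item[{\bf(H$_\sigma$)}] For some $\gamma\in(0,1]$ and $\kappa_0\ge1$,
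$$\kappa_0^{-1}|v|^2\le|\sigma(t,\x)v|^2\le\kappa_0|v|^2,\qquad|\sigma(t,\x)-\sigma(t,\y)|\le\kappa_0|\x-\y|_{\bf d}^\gamma .$$
\item[{\bf(H$_\F$)}] For some $\kappa_1>0$ and $\beta_1,\beta_2\in(0,1]$ with $\beta_i>1-1/H_i$, we have $|b(t,\x)|+|\F(t,0)|\le\kappa_1$ and
\begin{align*}
|F_1(t,\x)-F_1(t,\y)|&\le\kappa_1\big(|\x-\y|_{\bf d}^{\beta_1}+|\x-\y|\big),\\
|F_2(t,x_1,x_2)-F_2(t,x_1,y_2)|&\le\kappa_1\big(|x_2-y_2|^{\beta_2}+|x_2-y_2|\big),\\
|\nabla_{x_1}F_2(t,x_1,x_2)-\nabla_{x_1}F_2(t,y_1,x_2)|&\le\kappa_1|x_1-y_1|^\gamma .
\end{align*}
Moreover, $\nabla_{x_1}F_2$ takes its values in a compact convex set $\cE$ of invertible matrices.
\end{itemize}
The last condition is the weak H\"ormander type condition of \cite{CMPZ}. Let $\bth_t(\bxi)$ be any continuous solution of \eqref{SDE} with $b=\sigma=0$. It exists by Peano's theorem, and Lemma \ref{GRON} shows that the choice does not matter. Set
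$$
Q=(2H+1)d,\qquad g_\lambda(t,\x)=t^{-Q}\e^{-|\T_t^{-1}\x|^2/(2\lambda)},\qquad\Theta_T=(T,H,d,\gamma,\beta_1,\beta_2,\kappa_0,\kappa_1,\cE).
$$

\begin{theorem}\label{WP}
Under {\bf(H$_\sigma$)} and {\bf(H$_\F$)}, for every $H>0$, $T>0$ and $\bxi$, equation \eqref{SDE} has a weak solution on $[0,T]$, and its law is unique.
\end{theorem}

\begin{theorem}\label{HK}
Under the same assumptions, $\X_t$ has a continuous density $p(\bxi;t,\cdot)$ for $0<t\le T$. There are $C,\lambda\ge1$, depending only on $\Theta_T$, such that the following hold for all $\y\in\R^{2d}$.
\begin{itemize}
\item[(i)] (Two-sided estimates)
$$C^{-1}g_{1/\lambda}\big(t,\bth_t(\bxi)-\y\big)\le p(\bxi;t,\y)\le Cg_\lambda\big(t,\bth_t(\bxi)-\y\big).$$
\item[(ii)] (Regularity in the initial condition) If $b=0$, then for all $\boldsymbol z=(z_1,z_2)\in\R^{2d}$ with $|\T_t^{-1}\boldsymbol z|\le1$,
$$
|p(\bxi+\boldsymbol z;t,\y)-p(\bxi;t,\y)|\le C\bigg[\Big(\frac{|z_1|}{t^{H}}\Big)^{1\wedge\frac1H}+\Big(\frac{|z_2|}{t^{H+1}}\Big)^{\frac1{H+1}}\bigg]g_\lambda\big(t,\bth_t(\bxi)-\y\big).
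$$
\end{itemize}
\end{theorem}

For $H\le1$, (ii) is a gradient bound of order $t^{-H}$ in the first variable. Taking $F_2=x_1$ and integrating out $y_2$ gives the following.

\begin{corollary}\label{COR}
Let $H>0$ and $d\ge1$. Assume that $\sigma(t,x)$ is bounded, uniformly non-degenerate and H\"older continuous in $x$ with any exponent, uniformly in $t$. Assume that $b$ is bounded and measurable, and that $F_1(t,x)$ satisfies the bounds in {\bf(H$_\F$)}. Then \eqref{SVE} is weakly well posed. For $0<t\le T$ the density of $X_t$ satisfies
$$
C^{-1}t^{-Hd}\e^{-C|y-\theta_t|^2/t^{2H}}\le p(t,y)\le Ct^{-Hd}\e^{-|y-\theta_t|^2/(Ct^{2H})},
$$
where $\theta_t=\xi(t)+\int_0^tF_1(u,\theta_u)\dif u$.
\end{corollary}

\begin{remark}
By the Mandelbrot--Van Ness representation, a fractional Brownian motion $B^H$ is a multiple of $\int_0^tK(t-u)\dif W_u$ plus a continuous curve measurable with respect to the past of time $0$. This remains true for non-integer $H>1$, where $B^H$ is defined by integration. Conditioning on that curve, Corollary \ref{COR} gives weak well-posedness of $\dif X_t=F_1(t,X_t)\dif t+\dif B^H_t$ for $\beta_1>(1-1/H)_+$. As usual, solutions are understood in a filtration in which $W$ is a Brownian motion.
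\end{remark}

The next statement shows that the positive thresholds cannot be lowered. It is the Peano example used in \cite{C}.

\begin{proposition}\label{SHARP}
Let $d=1$, $\sigma=1$, $b=0$, $\bxi=0$ and $m_\beta(x)={\rm sign}(x)(|x|\wedge1)^\beta$. Uniqueness in law fails for $\F=(m_\beta(x_1),x_1)$ if $0<\beta<1-1/H_1$, and for $\F=(0,x_1+m_\beta(x_2))$ if $0<\beta<1-1/H_2$.
\end{proposition}

\begin{remark}
For $H=\frac12$, Theorems \ref{WP} and \ref{HK}(i) recover the well-posedness and the two-sided bounds of \cite[Theorem 1.1]{CMPZ}. Indeed, the velocity drift allowed there is the sum of a bounded function and a Lipschitz function. We do not treat the critical exponents, merely continuous $\sigma$, or distributional $F_1$.
\end{remark}

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $\Theta_T$ and on fixed auxiliary parameters, such as the order of a moment or of a derivative. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$.

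\section{Preliminaries}\label{PREL}

The process $\T_T^{-1}\X_{Tt}$ solves an equation of the same type, so we assume $T=1$ from now on.

\subsection{Scaling and flows}
The gain over the intrinsic scales is measured by
$$
\alpha:=\min\Big\{\tfrac12,\ \gamma H,\ \beta_1H,\ 1-(1-\beta_1)H_1,\ 1-(1-\beta_2)H_2\Big\}>0 .
$$
Let $A(t,\x,\y)=\int_0^1\nabla_{x_1}F_2(t,y_1+a(x_1-y_1),y_2)\dif a\in\cE$. For $r\in(0,1]$ put $\cA=1+|\T_r^{-1}(\x-\y)|$. Then $|\x-\y|_{\bf d}+|\x-\y|\lesssim r^H\cA$, and the assumptions give, omitting the time variable,
\begin{align}
|\sigma(\x)-\sigma(\y)|&\lesssim r^\alpha\cA,\label{S1}\\
r\,|F_1(\x)-F_1(\y)|&\lesssim r^\alpha(r^H\wedge r)\cA,\label{S2}\\
|F_2(\x)-F_2(\y)-A(\x,\y)(x_1-y_1)|&\lesssim r^{H+\alpha}\cA,\label{S3}\\
|F_2(\x)-F_2(\y)-\nabla_{x_1}F_2(\y)(x_1-y_1)|&\lesssim r^{H+\alpha}\cA^2.\label{S4}
\end{align}

\begin{lemma}\label{GRON}
Let $[s,s+r]\subset[0,1]$. If continuous functions satisfy $Y_t=Z_t+\int_s^t\F(u,Y_u)\dif u$ and $Y'_t=Z'_t+\int_s^t\F(u,Y'_u)\dif u$ on this interval, then
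$$\sup|\T_r^{-1}(Y-Y')|\lesssim1+\sup|\T_r^{-1}(Z-Z')|.$$
\end{lemma}
\begin{proof}
By \eqref{S2} and \eqref{S3}, $|\T_r^{-1}(\F(\x)-\F(\y))|\lesssim\cA/r$. Apply Gronwall's inequality.
\end{proof}

We denote by $\sigma^n,\F^n$ the mollifications of $\sigma,\F$ in space at scale $1/n$. They are globally Lipschitz in space and converge uniformly to $\sigma,\F$. For large $n$ they satisfy the assumptions with the constants $2\kappa_0,2\kappa_1$ and the same set $\cE$.

\subsection{Stochastic convolutions and states}

\begin{lemma}\label{CONV}
Let $t=s+r\le1$, let $G$ be progressively measurable, and put $N_q=\sup_u\|G_u\|_q$. The process $Z(\tau)=\int_s^{t\wedge\tau}K(\tau-u)G_u\dif W_u$ has a version that is continuous on $[s,\infty)$ and smooth on $(t,\infty)$. For $q\ge q_0(H)$, $k\ge0$ and $\rho>0$,
\begin{align}
\Big\|\sup_{[s,t+r]}|Z|\Big\|_q&\le C(H,d)\sqrt q\,N_q\,r^H,\label{Z1}\\
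\Big\|\sup_{[t+\rho/4,t+\rho]}|Z^{(k)}|\Big\|_q&\lesssim N_q\,\rho^{-k}\,r^{1/2}(r\vee\rho)^{H-1/2}.\label{Z2}
\end{align}
\end{lemma}
\begin{proof}
For $\tau,\tau'\in[s,t+r]$, the Burkholder--Davis--Gundy and Minkowski inequalities give
$$\|Z(\tau)-Z(\tau')\|_q\le C\sqrt q\,N_q\,r^H(|\tau-\tau'|/r)^{H\wedge\frac12}.$$
Kolmogorov's chaining argument, whose constant is bounded for $q\ge q_0$, yields \eqref{Z1}. For $\tau\in[t+\rho/4,t+\rho]$ we may differentiate under the integral, so
$$\|Z^{(k)}(\tau)\|_q^2\lesssim N_q^2\rho^{-2k}\int_0^r(\rho+u)^{2H-1}\dif u\lesssim N_q^2\rho^{-2k}\,r\,(r\vee\rho)^{2H-1}.$$
Now use $\sup_I|f|\le|I|^{-1}\int_I|f|+\int_I|f'|$ to obtain \eqref{Z2}.
\end{proof}

A \emph{state at time $s$} is an element $\bxi=(\xi^1,\xi^2)$ of $\cS_s=C([s,\infty);\R^d)\times\R^d$. We write $\bxi(\tau)=(\xi^1(\tau),\xi^2)$. A solution starting from $(s,\bxi)$ is defined on $[s,1]$ by \eqref{SDE}, with $s$ as the lower limit of integration. It depends on $\xi^1$ only through its restriction to $[s,1]$. The flow $\bth_{t,s}(\bxi)$ is defined in the same way.

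Put $M_t=\int_s^t(b\,\dif u+\sigma\,\dif W_u)$. The state of the solution at time $t$ is $\Xi_t=(\Xi^1_t,X^2_t)\in\cS_t$, where
$$
\Xi^1_t(\tau)=\xi^1(\tau)+\int_s^tK(\tau-u)\dif M_u+\int_s^tF_1(u,\X_u)\dif u,\qquad\tau\ge t .
$$
By the stochastic Fubini theorem, the first line of \eqref{SDE} is equivalent to
\begin{equation}\label{PATH}
\int_s^t\Big(X^1_\tau-\xi^1(\tau)-\int_s^\tau F_1(u,\X_u)\dif u\Big)\dif\tau=\int_s^tK(t-u)M_u\dif u .
\end{equation}
A weak solution is thus a continuous pair $(\X,M)$ that satisfies \eqref{PATH} and the second line of \eqref{SDE}, and for which $M-\int b\,\dif u$ is a martingale with bracket $\int\sigma\sigma^*\dif u$. One recovers $W$ as $\int\sigma^{-1}(\dif M-b\,\dif u)$. This description is stable under conditioning. Working on the canonical space of $(\X,M)$, we get the usual \emph{restart property}: under a regular conditional probability given $\cF_t$, the process $(\X_\tau)_{\tau\ge t}$ is almost surely a solution starting from $(t,\Xi_t)$.

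\begin{lemma}\label{EXIST}
Let $b=0$. The solutions with coefficients $\sigma^n,\F^n$ starting from $(s,\bxi)$ are tight, and every limit point is a weak solution with coefficients $\sigma,\F$.
\end{lemma}
\begin{proof}
The approximate equations are strongly well posed by Picard iteration. By Lemma \ref{GRON} and Lemma \ref{CONV}, with its proof, the pairs $(\X^n-\bxi,M^n)$ have bounded moments and satisfy Kolmogorov's criterion uniformly in $n$. The description above passes to the limit, because the coefficients converge uniformly and are continuous in space.
\end{proof}

\subsection{Smooth directions}
Let $m=\lfloor H+\frac12\rfloor+1$, and fix a base time $s$. A \emph{direction of range $\rho$} is a function $\varphi\in C^m(\R;\R^d)$ supported in $[s,s+\rho]$. We set
$$[\varphi]_\rho=\rho^{m-H}\sup|\varphi^{(m)}|,\qquad\text{so that}\quad\sup|\varphi|\le\rho^H[\varphi]_\rho,$$
and we write $\bxi+\varphi$ for $(\xi^1+\varphi,\xi^2)$.

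\begin{lemma}\label{CM}
Every direction of range $\rho$ can be written as $\varphi(\tau)=\int_s^\tau K(\tau-u)h(u)\dif u$, where $h$ depends linearly on $\varphi$ and $\|h\|_{L^2(s,\infty)}\lesssim[\varphi]_\rho$.
\end{lemma}
\begin{proof}
Let $a=m-H-\frac12\in(0,1]$ and $h(\tau)=\Gamma(a)^{-1}\int_s^\tau(\tau-u)^{a-1}\varphi^{(m)}(u)\dif u$. The identity is the semigroup property of fractional integration. For $\tau\le s+2\rho$ we have $|h(\tau)|\lesssim[\varphi]_\rho\rho^{-1/2}$. For $\tau>s+2\rho$, integrating by parts $m$ times gives $|h(\tau)|\lesssim[\varphi]_\rho\rho^{H+1}(\tau-s)^{-H-3/2}$.
\end{proof}

For a solution starting from $(s,\bxi)$, define
$$
L_h=\exp\Big(\int_s^1\sigma^{-1}(u,\X_u)h(u)\cdot\dif W_u-\frac12\int_s^1|\sigma^{-1}(u,\X_u)h(u)|^2\dif u\Big).
$$
By Girsanov's theorem, under $L_h\P$ the same process $\X$ is a solution starting from $(s,\bxi+\varphi)$. We extend $L_h$ analytically to complex $h$. For real $h,h'$,
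\begin{equation}\label{GIR}
|L_{h+{\rm i}h'}|\le\e^{\kappa_0\|h'\|^2_{L^2}/2}L_h,\qquad L_h^2\le\e^{\kappa_0\|h\|_{L^2}^2}L_{2h}.
\end{equation}

Fix a smooth nonincreasing function $\chi$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. For the base time $s$, put
$$\chi_\rho(\tau)=\chi\big((\tau-s)/\rho\big),\qquad\psi_\rho=\chi_\rho-\chi_{\rho/2}.$$
Then $\psi_\rho\ge0$ is supported in $[s+\rho/4,s+\rho]$, and $\rho/4\le\int\psi_\rho\le\rho$.

\subsection{The frozen system}\label{FROZ}
Fix $s<t=s+r\le1$ and a reference state $\bxi_0\in\cS_s$. Let
$$\bth_u=\bth_{u,s}(\bxi_0),\qquad\sigma^0_u=\sigma(u,\bth_u),\qquad A_u=\nabla_{x_1}F_2(u,\bth_u).$$
The \emph{proxy} starting from $\bxi\in\cS_s$ is the Gaussian process on $[s,t]$ defined by
\begin{align*}
\wt X^1_\tau&=\xi^1(\tau)+\int_s^\tau K(\tau-u)\sigma^0_u\dif W_u+\int_s^\tau F_1(u,\bth_u)\dif u,\\
\wt X^2_\tau&=\xi^2+\int_s^\tau\big[F_2(u,\bth_u)+A_u(\wt X^1_u-\theta^1_u)\big]\dif u .
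\end{align*}
Its state $\wt\Xi_t$ at time $t$ is defined like $\Xi_t$, with $\sigma^0_u\dif W_u$ and $F_1(u,\bth_u)$ in place of $\dif M_u$ and $F_1(u,\X_u)$.

\begin{lemma}\label{PROXY}
Assume that $\sup_{[s,t]}|\T_r^{-1}(\bxi-\bxi_0)|\lesssim1$. Let $\X$ be a solution starting from $(s,\bxi)$ with coefficients $b,\sigma',\F'$, where $|\sigma'-\sigma|+|\F'-\F|\le r^{H+1}$. Then, for every $q$,
\begin{gather*}
\Big\|\sup_{[s,t]}|\T_r^{-1}(\X-\bth)|\Big\|_q\lesssim1,\qquad\Big\|\sup_{[s,t]}|\T_r^{-1}(\X-\wt\X)|\Big\|_q\lesssim r^\alpha,\\
\sup_{u\in[s,t]}\|\sigma'(u,\X_u)-\sigma^0_u\|_q\lesssim r^\alpha,\qquad\Big\|\int_s^t|F'_1(u,\X_u)-F_1(u,\bth_u)|\dif u\Big\|_q\lesssim r^\alpha(r^H\wedge r).
\end{gather*}
If $\bxi=\bxi_0$, then $\T_r^{-1}(\wt\X_t-\bth_t)$ is a centered Gaussian vector whose covariance has eigenvalues between $C^{-1}$ and $C$.
\end{lemma}
\begin{proof}
The drift $b$ contributes $O(r^{H+1/2})$ to $X^1$. The first bound follows from Lemma \ref{GRON} and \eqref{Z1}. The two bounds on the second line then follow from \eqref{S1} and \eqref{S2}. With \eqref{Z1}, they give $\|\sup|X^1-\wt X^1|\|_q\lesssim r^{H+\alpha}$. By \eqref{S4}, the derivative of $X^2-\wt X^2$ is $A_u(X^1_u-\wt X^1_u)$ plus a term of order $r^{H+\alpha}$ in $L^q$. This proves the second bound.

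Let $\bxi=\bxi_0$. By convexity, $\int_u^tK(\tau-u)A_\tau\dif\tau=K(t-u)(t-u)\bar A_u/(H+\frac12)$ for some $\bar A_u\in\cE$. So the variance in a direction $(v_1,v_2)$ is comparable to
$$\int_0^1a^{2H-1}|v_1+a\,w(a)|^2\dif a,\qquad\text{where }C_1^{-1}|v_2|\le|w(a)|\le C_1|v_2|$$
for some $C_1\ge1$. The upper bound is clear. For the lower bound, restrict the integral to $a\ge\frac12$ if $|v_2|\ge4C_1|v_1|$, and to $a\le(8C_1^2)^{-1}$ otherwise.
\end{proof}

\section{Oscillation estimates for SDEs with Lipschitz coefficients}\label{SMOOTH}

In this section $b=0$. The symbol $\E_{s,\bxi}$ refers to the unique solution starting from $(s,\bxi)$ of an equation whose coefficients satisfy {\bf(H$_\sigma$)} and {\bf(H$_\F$)} and are Lipschitz in space. The constants in $\lesssim$ do not depend on the Lipschitz norms.

\subsection{From oscillations to derivatives}
Take $t$ as base time. Let $\cU_t$ be the class of functions $U(\bxi)=\E_{t,\bxi}\Psi$ on $\cS_t$, where $\Psi$ is a bounded complex Borel functional of $(\X_\tau)_{\tau\in[t,1]}$ with $\sup_{\bxi}\E_{t,\bxi}|\Psi|\le1$.

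We say that $\bz=(\zeta^1,\zeta^2)\in\cS_t$ is a \emph{perturbation of range $\rho$} if $\zeta^1$ vanishes on $[t+\rho,\infty)$. Unlike a direction, $\zeta^1$ need not be smooth, nor vanish at $t$. Set
$$
|\bz|_\rho=\max\big\{\rho^{-H}\sup|\zeta^1|,\ \rho^{-H-1}|\zeta^2|\big\},\qquad\omega_U(\rho)=\sup|U(\bxi+\bz)-U(\bxi)|,
$$
where the last supremum is over all $\bxi\in\cS_t$ and all perturbations of range $\rho$ with $|\bz|_\rho\le1$. Note that $\omega_U\le2$.

\begin{lemma}\label{INTER}
Let $U\in\cU_t$ and $\eta\in(0,1)$. Then $U$ is smooth along every finite family of directions, and the derivative $\p_\varphi U(\bxi)$ is linear in $\varphi$. If $\varphi$ is a direction of range $\rho$, and $\varphi'$ and $\bz$ are a direction and a perturbation of range $\rho'$, then, uniformly in $\bxi$,
\begin{align}
|U(\bxi+\bz)-U(\bxi)|&\lesssim(1+|\bz|_{\rho'})\,\omega_U(\rho')^{1-\eta},\label{Ia}\\
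|\p_\varphi U(\bxi)|&\lesssim[\varphi]_\rho\,\omega_U(\rho)^{1-\eta},\label{Ib}\\
|\p_\varphi U(\bxi+\bz)-\p_\varphi U(\bxi)|&\lesssim[\varphi]_\rho(1+|\bz|_{\rho'})\,\omega_U(\rho')^{1-\eta},\label{Ic}\\
|\p_\varphi\p_{\varphi'}U(\bxi)|&\lesssim[\varphi]_\rho[\varphi']_{\rho'}\,\omega_U(\rho\wedge\rho')^{1-\eta}.\label{Id}
\end{align}
\end{lemma}
\begin{proof}
Let $\varphi_i$ be directions with $[\varphi_i]_{\rho_i}\le1$, and let $h_i$ be given by Lemma \ref{CM}. For real $a_i$,
$$U\Big(\bxi+\sum a_i\varphi_i\Big)=\E_{t,\bxi}\big[\Psi L_{\sum a_ih_i}\big].$$
The right-hand side is an entire function of $(a_1,\dots,a_k)$. By \eqref{GIR} and the definition of $\cU_t$, it is bounded by $\exp(C_k\sum|{\rm Im}\,a_i|^2)$. Cauchy's formula gives
\begin{equation}\label{CAUCHY}
|\p_{\varphi_1}\cdots\p_{\varphi_k}U|\lesssim1\quad\text{on }\cS_t .
\end{equation}
We use the following elementary inequality for functions on $[0,1]$:
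\begin{equation}\label{LK}
\sup|f|\le\eps\lesssim1\quad\text{and}\quad\sup|f^{(k)}|\lesssim1\qquad\Longrightarrow\qquad|f'(0)|\lesssim\eps^{1-1/k}.
\end{equation}
Indeed, by Taylor's formula, $f'(0)$ is a fixed linear combination of the numbers $f(ja)/a$, $0\le j<k$, up to an error $O(a^{k-1})$. Take for $a$ a small multiple of $\eps^{1/k}$.

By homogeneity, and by dividing $\bz$ into equal parts, we may assume that $[\varphi]_\rho,[\varphi']_{\rho'},|\bz|_{\rho'}\le1$. Then \eqref{Ia} is immediate. Choose $k$ with $(1-1/k)^2\ge1-\eta$. Apply \eqref{LK} to
$$a\mapsto U(\bxi+a\varphi)-U(\bxi)\qquad\text{and}\qquad a\mapsto U(\bxi+\bz+a\varphi)-U(\bxi+a\varphi).$$
This gives \eqref{Ib} and \eqref{Ic}, with the exponent $1-1/k$. For \eqref{Id}, assume by symmetry that $\rho'\le\rho$. The function $a\mapsto\p_\varphi U(\bxi+a\varphi')-\p_\varphi U(\bxi)$ is $O(\omega_U(\rho')^{1-1/k})$ on $[0,1]$ by the bound just proved. Apply \eqref{CAUCHY} and \eqref{LK} once more.
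\end{proof}

\subsection{The one-step estimate}
From now on we fix
$$\delta=\frac{\alpha}{2(H+1)},\qquad\eta=\frac{\delta\,(H\wedge1)}8 .$$

\begin{proposition}\label{STEP}
Let $\X$ be as in Lemma \ref{PROXY}, with $b=0$; its coefficients need not be Lipschitz. Let $U\in\cU_t$, $\nu\in(0,1]$, $\ell\in[r,1]$ and $\Lambda>0$. If $\omega_U(\rho)\le\Lambda(\rho/\ell)^\nu$ for all $\rho>0$, then
$$
\big|\E U(\Xi_t)-\E U(\wt\Xi_t)\big|\lesssim\Lambda^{1-\eta}(r/\ell)^{\nu(1+\delta/2)}.
$$
\end{proposition}
\begin{proof}
The base time is $t$. Let $w(\rho)=(\Lambda(\rho/\ell)^\nu)^{1-\eta}$, so that Lemma \ref{INTER} holds with $w$ in place of $\omega_U^{1-\eta}$. Since $\nu\le1$,
\begin{equation}\label{W}
w(\rho)\le(1\vee\rho/r)\,w(r).
\end{equation}
All scales $\rho,\rho'$ below belong to $\{2^kr:k\in\mathbb Z\}\cap(0,4)$. Let $r'$ be the scale in $(\frac12r^{1+\delta},r^{1+\delta}]$. The number of scales above $r'$ is at most $J\lesssim\log(2/r)$. For every scale $\rho_0$,
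$$1=\chi_{\rho_0}+\sum_{\rho>\rho_0}\psi_\rho\quad\text{on }[t,1].$$
We use this identity freely, since $U$ does not depend on the curve after time $1$.

We have $\Xi_t=\wt\Xi_t+(\Delta+e,z)$, where $z=X^2_t-\wt X^2_t$ and
$$
\Delta(\tau)=\int_s^tK(\tau-u)\big(\sigma'(u,\X_u)-\sigma^0_u\big)\dif W_u,\qquad e=\int_s^t\big(F_1'(u,\X_u)-F_1(u,\bth_u)\big)\dif u .
$$
Lemmas \ref{CONV} and \ref{PROXY} give
\begin{gather}
\Big\|\sup_{[t,t+r]}|\Delta|\Big\|_2\lesssim r^{H+\alpha},\qquad\|e\|_2\lesssim r^\alpha(r^H\wedge r),\qquad\|z\|_2\lesssim r^{H+1+\alpha},\label{B1}\\
\big\|[\psi_\rho\Delta]_\rho\big\|_2\lesssim\begin{cases}r^\alpha(r/\rho)^H&\text{if }\rho\le2r,\\ r^\alpha(r/\rho)^{1/2}&\text{if }\rho\ge r.\end{cases}\label{B2}
\end{gather}
Split $\Delta$ into $\chi_r\Delta$ and $\Delta^\sharp=(1-\chi_r)\Delta$.

\medskip\noindent\emph{Step 1: the drift and the near part of the noise.}
Put $\zeta^1=\chi_r\Delta+e$. By \eqref{Ia} and \eqref{Ib},
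\begin{equation}\label{FIRST}
\big|U(\Xi_t)-U(\wt\Xi_t+\Delta^\sharp)\big|\lesssim\big(1+|(\chi_{r'}\zeta^1,z)|_{r'}\big)w(r')+\sum_{\rho>r'}[\psi_\rho\zeta^1]_\rho\,w(\rho).
\end{equation}
By \eqref{B1}, $\E|(\chi_{r'}\zeta^1,z)|_{r'}\lesssim r^\alpha(r/r')^{H+1}\lesssim1$. For $r'<\rho\le2r$, \eqref{B1} and \eqref{B2} give
$$\E[\psi_\rho\zeta^1]_\rho\lesssim r^\alpha(r/\rho)^H\lesssim r^{\alpha-\delta H}.$$
For $\rho>2r$ we have $\psi_\rho\zeta^1=\psi_\rho e$. Then \eqref{W} and \eqref{B1} give
$$\E[\psi_\rho\zeta^1]_\rho\,w(\rho)\lesssim\|e\|_2\,\rho^{1-H}r^{-1}w(r)\lesssim r^\alpha w(r),$$
because $\rho^{1-H}\lesssim1\vee r^{1-H}$. Since $\delta H<\alpha/2$, the expectation of \eqref{FIRST} is
$$\lesssim w(r')+Jr^{\alpha-\delta H}w(r)\lesssim w(r')+r^{\alpha/2}w(r).$$

\medskip\noindent\emph{Step 2: the distant part of the noise.}
Let $\bar\bxi=\E\wt\Xi_t$, which is a deterministic state. For $a\in[0,1]$ put $\bz_a=\wt\Xi_t-\bar\bxi+a\Delta^\sharp$. Then
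$$
U(\wt\Xi_t+\Delta^\sharp)-U(\wt\Xi_t)=\sum_{\rho>r}\int_0^1\p_{\psi_\rho\Delta}U(\bar\bxi+\bz_a)\dif a .
$$
The map $\varphi\mapsto\p_\varphi U(\bar\bxi)$ is a deterministic bounded linear functional on the directions of range $\rho$. The random direction $\psi_\rho\Delta$ is integrable and centered. Hence
\begin{equation}\label{CANCEL}
\E\,\p_{\psi_\rho\Delta}U(\bar\bxi)=0 .
\end{equation}
The first component of $\wt\Xi_t-\bar\bxi$ is the stochastic convolution of $\sigma^0$, and the second is the integral over $[s,t]$ of that convolution against $A$. So Lemma \ref{CONV} and \eqref{B2} give
$$
\big\||(\chi_r\zeta^1_a,\zeta^2_a)|_r\big\|_2\lesssim1,\qquad\big\|[\psi_{\rho'}\zeta^1_a]_{\rho'}\big\|_2\lesssim(r/\rho')^{1/2}\quad\text{for }\rho'>r .
$$
We pass from $\bar\bxi$ to $\bar\bxi+\bz_a$ by adding these pieces one at a time. Using \eqref{Ic}, \eqref{Id}, \eqref{B2} and the Cauchy--Schwarz inequality, we obtain
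\begin{align*}
\E\big|\p_{\psi_\rho\Delta}U(\bar\bxi+\bz_a)-\p_{\psi_\rho\Delta}U(\bar\bxi)\big|
&\lesssim r^\alpha\Big(\frac r\rho\Big)^{1/2}\Big[w(r)+\sum_{\rho'>r}\Big(\frac r{\rho'}\Big)^{1/2}w(\rho\wedge\rho')\Big]\\
&\lesssim Jr^\alpha w(r).
\end{align*}
The last step holds because $w(\rho\wedge\rho')\le w(r)\sqrt{\rho\rho'}/r$ by \eqref{W}. Summing over $\rho$ and using \eqref{CANCEL},
$$\big|\E U(\wt\Xi_t+\Delta^\sharp)-\E U(\wt\Xi_t)\big|\lesssim J^2r^\alpha w(r)\lesssim r^{\alpha/2}w(r).$$

\medskip
Since $\delta\le\alpha/2$, the two steps give a total error $\lesssim r^{\delta\nu(1-\eta)}w(r)$. We conclude using $r\le r/\ell\le1$ and $(1-\eta)(1+\delta)\ge1+\delta/2$.
\end{proof}

\subsection{Improvement of the oscillation}
Put $\mu=\delta/4$ and $c=\eta/(1+\mu)$.

\begin{proposition}\label{OSC}
Let $t_1\in(0,1]$, and let $\Psi$ be a bounded Lipschitz functional on $C([t_1,1];\R^{2d})$. Assume that $\E_{s,\bxi}|\Psi|\le1$ for all $s\le t_1$ and $\bxi\in\cS_s$. Then $U_s(\bxi)=\E_{s,\bxi}\Psi$ satisfies
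$$\omega_{U_s}(\rho)\lesssim\Big(\frac\rho{t_1-s}\Big)^{1+c},\qquad0\le s<t_1,\ \rho>0 .$$
The constant does not depend on $\Psi$ or $t_1$.
\end{proposition}
\begin{proof}
For $\nu>0$ define
$$\Lambda_\nu=2\vee\sup\Big\{\omega_{U_s}(\rho)\Big(\frac{t_1-s}\rho\Big)^\nu:\ 0\le s<t_1,\ 0<\rho\le t_1-s\Big\}.$$
This quantity is nondecreasing in $\nu$, and $\omega_{U_s}(\rho)\le\Lambda_\nu(\rho/(t_1-s))^\nu$ for all $\rho>0$. With Lipschitz coefficients, the singular Gronwall inequality and \eqref{Z1} show that the solution depends in a Lipschitz way on the initial state, for the supremum norm and in $L^q(\Omega)$. Hence $\Lambda_{\nu_0}<\infty$ for $\nu_0=H\wedge1$. This qualitative fact is our only use of the Lipschitz norms. We claim that
\begin{equation}\label{IMPROVE}
\nu\in(0,1],\quad\Lambda_\nu<\infty\qquad\Longrightarrow\qquad\Lambda_{\nu(1+c)}\lesssim\Lambda_\nu^{1-\eta}.
\end{equation}
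Granting this, $\Lambda_{\nu_0}\le\Lambda_{\nu_0(1+c)}\lesssim\Lambda_{\nu_0}^{1-\eta}$, so $\Lambda_{\nu_0}\lesssim1$. Finitely many applications of \eqref{IMPROVE} give $\Lambda_1\lesssim1$, and one more gives $\Lambda_{1+c}\lesssim1$.

To prove \eqref{IMPROVE}, take $s<t_1$ as base time, and let $\ell=t_1-s$ and $\rho\le\ell$. Define $r\in[\rho,\ell]$ by
$$\rho/\ell=(r/\ell)^{1+\mu}.$$
If $r>\ell/2$, the bound $\omega_{U_s}\le2$ suffices. So assume $r\le\ell/2$, and let $t=s+r$. Let $\bxi\in\cS_s$, and let $\bz$ be a perturbation of range $\rho$ with $|\bz|_\rho\le1$. Freeze the coefficients on $[s,t]$ with reference state $\bxi$.

Since $\zeta^1$ vanishes after time $t$, the states at time $t$ of the proxies starting from $\bxi+\bz$ and from $\bxi$ have the same first component. Their second components differ by
$$v=\zeta^2+\int_s^tA_u\zeta^1(u)\dif u,\qquad|v|\lesssim\rho^{H+1}.$$
We reproduce this difference with a smooth direction. By convexity of $\cE$, the matrix $B=\int_s^tA_u\psi_r(u)\dif u$ is invertible and $|B^{-1}|\lesssim1/r$. The direction $\varphi=\psi_rB^{-1}v$ has range $r$, and
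$$[\varphi]_r\lesssim(\rho/r)^{H+1}=(r/\ell)^{\mu(H+1)}.$$
By construction, the proxies starting from $\bxi+\bz$ and from $\bxi+\varphi$ have the same state at time $t$.

By the restart property, $U_s(\bxi')=\E_{s,\bxi'}U_t(\Xi_t)$ for every $\bxi'$. Moreover $U_t\in\cU_t$ and $t_1-t\ge\ell/2$. We apply Proposition \ref{STEP}, with $\ell/2$ in place of $\ell$, to both starting states and get
$$|U_s(\bxi+\bz)-U_s(\bxi+\varphi)|\lesssim\Lambda_\nu^{1-\eta}(r/\ell)^{\nu(1+2\mu)}.$$
On the other hand, \eqref{Ib} and $\nu\le1$ give
$$|U_s(\bxi+\varphi)-U_s(\bxi)|\lesssim\Lambda_\nu^{1-\eta}(r/\ell)^{\nu(1-\eta+\mu(H+1))}.$$
Since $\eta=\mu(H\wedge1)/2$, both exponents are at least $\nu(1+\mu+\eta)=\nu(1+c)(1+\mu)$. Therefore $\omega_{U_s}(\rho)\lesssim\Lambda_\nu^{1-\eta}(\rho/\ell)^{\nu(1+c)}$, which is \eqref{IMPROVE}.
\end{proof}

\section{Density bounds}\label{DENS}

In this section $\X$ is any weak solution starting from $(s,\bxi)$, under {\bf(H$_\sigma$)} and {\bf(H$_\F$)} only. We do not use uniqueness. We fix $t=s+\ell\le1$ and write $\bth=\bth_{t,s}(\bxi)$. Let $\varrho$ be a smooth probability density supported in the unit ball of $\R^{2d}$, and let $\varrho_\eps(\x)=\eps^{-Q}\varrho(\T_\eps^{-1}\x)$.

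\subsection{Diagonal estimates}

\begin{proposition}\label{DIAG}
The vector $\X_t$ has a continuous density $p$, and $p\lesssim\ell^{-Q}$. There is $\ell_0>0$, depending only on $\Theta_T$, such that $p(\bth)\gtrsim\ell^{-Q}$ whenever $\ell\le\ell_0$.
\end{proposition}
\begin{proof}
Let $\delta'=\alpha/(2(Q+H+1))$, $c'=\delta'H$ and $\pi_r(\x)=r^{-Q}(1+|\T_r^{-1}\x|)^{-2d-1}$.

Consider first a solution starting at time $t-r$ from a deterministic state, and take that state as reference in Section \ref{FROZ}. Let $\wt p$ and $\boldsymbol m$ be the density and the mean of $\wt\X_t$. We claim that, for $\frac12r^{1+\delta'}\le\eps\le r^{1+\delta'}$,
\begin{equation}\label{LOC}
|\E\varrho_\eps(\X_t-\y)-\wt p(\y)|\lesssim r^{c'}\pi_r(\boldsymbol m-\y)\lesssim r^{c'}\,\E\pi_r(\X_t-\y).
\end{equation}
Indeed,
$$|\varrho_\eps(\x)-\varrho_\eps(\x')|\lesssim\eps^{-Q}(r/\eps)^{H+1}|\T_r^{-1}(\x-\x')|\lesssim r^{-Q-\alpha/2}|\T_r^{-1}(\x-\x')|.$$
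Also, $\varrho_\eps(\X_t-\y)-\varrho_\eps(\wt\X_t-\y)$ vanishes unless $\T_r^{-1}(\X_t-\y)$ or $\T_r^{-1}(\wt\X_t-\y)$ lies in the unit ball. By Lemma \ref{PROXY} and Markov's inequality, this event has probability $\lesssim(1+|\T_r^{-1}(\boldsymbol m-\y)|)^{-4d-2}$. The Cauchy--Schwarz inequality and Lemma \ref{PROXY} give
$$\E|\varrho_\eps(\X_t-\y)-\varrho_\eps(\wt\X_t-\y)|\lesssim r^{\alpha/2}\pi_r(\boldsymbol m-\y).$$
The gradient bound for the Gaussian density $\wt p$ gives
$$|\E\varrho_\eps(\wt\X_t-\y)-\wt p(\y)|\lesssim(\eps/r)^H\pi_r(\boldsymbol m-\y).$$
This proves the first inequality in \eqref{LOC}. The second holds because $|\T_r^{-1}(\X_t-\boldsymbol m)|\lesssim1$ with probability at least $\frac12$.

We return to the solution starting at time $s$. Put
$$\eps_k=2^{-k}\ell^{1+\delta'},\qquad r_k=\eps_k^{1/(1+\delta')}\le\ell,\qquad p_k(\y)=\E\varrho_{\eps_k}(\X_t-\y).$$
Restart at time $t-r_k$, apply \eqref{LOC} with $\eps_k$ and with $\eps_{k+1}$, subtract, and take expectations. Since $\pi_{r_k}\lesssim\pi_{r_k}*\varrho_{\eps_k}$ and $\int\pi_{r_k}\lesssim1$, we get
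$$|p_{k+1}(\y)-p_k(\y)|\lesssim r_k^{c'}\,\E\pi_{r_k}(\X_t-\y)\lesssim r_k^{c'}\sup p_k .$$
Now $\sum_kr_k^{c'}\lesssim\ell^{c'}$. Hence $\sup p_k\lesssim\sup p_0$, and $p_k$ converges uniformly to a continuous function $p$ with $\sup|p-p_0|\lesssim\ell^{c'}\sup p_0$. This limit is the density of $\X_t$.

Finally, \eqref{LOC} with $r=\ell$ gives $\sup|p_0-\wt p|\lesssim\ell^{c'-Q}$, and hence $\sup|p-\wt p|\lesssim\ell^{c'-Q}$. Since $\sup\wt p=\wt p(\bth)$ is comparable to $\ell^{-Q}$, both assertions follow.
\end{proof}

\subsection{Derivation of the upper bound}\label{UP}
Let $D=|\T_\ell^{-1}(\bth-\y)|$. By Proposition \ref{DIAG}, we may assume that $D$ exceeds a large constant. Put $s_j=t-2^{-j}\ell$ and
$$S_j=(2^{-j}\ell)^{-H}\sup_{\tau\in[s_j,t]}\Big|\int_{s_j}^{s_{j+1}\wedge\tau}K(\tau-u)\sigma(u,\X_u)\dif W_u\Big|.$$
The variable $S_j$ is $\cF_{s_{j+1}}$-measurable. By \eqref{Z1}, $\|S_j\|_q\le C\sqrt q$, so $\P(S_j\ge a)\lesssim\e^{-a^2/C}$. By Lemma \ref{GRON},
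$$|\T_\ell^{-1}(\X_t-\bth)|\lesssim1+\sum_{j\ge0}2^{-jH}S_j .$$
Let $O$ be a small ball centered at $\y$. On the event $\{\X_t\in O\}$, there is therefore an index $j$ with $S_j\ge2^{jH/2}D/C$. Restarting at time $s_{j+1}$ and using Proposition \ref{DIAG},
$$\P(\X_t\in O)\lesssim|O|\sum_{j\ge0}(2^{-j}\ell)^{-Q}\e^{-2^{jH}D^2/C}\lesssim|O|\,\ell^{-Q}\e^{-D^2/C'}.$$
Shrinking $O$ to $\y$ gives $p(\y)\lesssim g_\lambda(\ell,\bth-\y)$.

\subsection{Derivation of the lower bound}\label{LOW}
The base time is $s$, and $D$ is as above.

\begin{lemma}[Control problem]\label{CTRL}
After decreasing $\ell_0$, the following holds for $\ell\le\ell_0$. For every $\y$ there is a direction $\varphi$ of range $2\ell$, with $[\varphi]_{2\ell}\lesssim1+D$, such that some flow starting from $(s,\bxi+\varphi)$ equals $\y$ at time $t$.
\end{lemma}
\begin{proof}
Suppose first that $\F$ is Lipschitz in space. For $v=(v_1,v_2)\in\R^{2d}$, let $\varphi_v=\ell^H(\psi_{2\ell}v_1+\psi_\ell v_2)$, and let $\bth^v$ be the flow starting from $\bxi+\varphi_v$. It depends continuously on $v$. By Lemma \ref{GRON}, $|\T_\ell^{-1}(\bth^v-\bth^0)|\lesssim1+|v|$ on $[s,t]$. We have $\psi_{2\ell}(t)=1$ and $\psi_\ell(t)=0$. So \eqref{S2} and \eqref{S3} give, with $A^v_u=A(u,\bth^v_u,\bth^0_u)$,
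$$
\T_\ell^{-1}(\bth^v_t-\bth^0_t)=\mathbf B(v)v+e(v),\qquad\mathbf B(v)=\begin{pmatrix}\mathbb I_{d\times d}&0\\ \frac1\ell\int_s^tA^v_u\psi_{2\ell}\dif u&\frac1\ell\int_s^tA^v_u\psi_\ell\dif u\end{pmatrix}.
$$
Here $\mathbf B$ and $e$ are continuous, and $|e(v)|\lesssim\ell^\alpha(1+|v|)$. By convexity of $\cE$, $|\mathbf B(v)^{-1}|\lesssim1$. For small $\ell$, the map
$$v\mapsto\mathbf B(v)^{-1}\big(\T_\ell^{-1}(\y-\bth^0_t)-e(v)\big)$$
sends a ball of radius $C(1+D)$ into itself. By Brouwer's theorem it has a fixed point $v$, and then $\bth^v_t=\y$.

In general, apply this to $\F^n$. By Lemma \ref{GRON}, for large $n$ this changes $D$ by at most a constant. Then pass to the limit along a subsequence, using the Arzel\`a--Ascoli theorem.
\end{proof}

Let $\ell\le\ell_0$. Take $\varphi$ from Lemma \ref{CTRL} and the corresponding $h$ from Lemma \ref{CM}. Denote by $p^{(k)}$ the density of $\X_t$ under $L_{kh}\P$, for $k=1,2$. Under this measure, $\X$ is a solution starting from $\bxi+k\varphi$. Proposition \ref{DIAG} therefore gives $p^{(1)}(\y)\gtrsim\ell^{-Q}$ and $p^{(2)}(\y)\lesssim\ell^{-Q}$. By the Cauchy--Schwarz inequality and \eqref{GIR},
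$$\E[L_h;\X_t\in O]^2\le\e^{\kappa_0\|h\|_{L^2}^2}\,\P(\X_t\in O)\,\E[L_{2h};\X_t\in O].$$
Shrinking $O$ to $\y$, we obtain
$$p(\y)\ge\e^{-\kappa_0\|h\|^2_{L^2}}\,\frac{p^{(1)}(\y)^2}{p^{(2)}(\y)}\gtrsim\ell^{-Q}\e^{-CD^2}.$$

Now let $\ell>\ell_0$, and restart at time $t-\ell_0$. By Lemma \ref{PROXY}, the flow of the restarted solution ends within a bounded distance of $\boldsymbol m=\E[\X_t\mid\cF_{t-\ell_0}]$. The previous bound and Jensen's inequality give
$$p(\y)\gtrsim\E\,\e^{-C|\boldsymbol m-\y|^2}\ge\e^{-C\E|\X_t-\y|^2}\gtrsim\e^{-C'|\bth-\y|^2}.$$
This is the required bound, since $\ell_0<\ell\le1$.

\section{Proof of the main theorems}\label{PROOF}

\begin{proof}[Proof of Theorem \ref{WP}]
Assume first that $b=0$. Existence is Lemma \ref{EXIST}. Let $V(u,\x)$ be real, bounded, measurable, and Lipschitz in $\x$ uniformly in $u$. In this proof, constants may also depend on $V$. Put
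$$\Phi_s=\exp\Big({\rm i}\int_{s\wedge1}^1V(u,\X_u)\dif u\Big),\qquad U^n_s(\bxi)=\E^n_{s,\bxi}\Phi_s,$$
where $\E^n$ refers to the coefficients $\sigma^n,\F^n$. Then $U^n_s\in\cU_s$. For $\rho>0$, write
$$\Phi_s=1+(\Phi_s-\Phi_{s+\rho})+\sum_{k\ge0}\big(\Phi_{s+2^k\rho}-\Phi_{s+2^{k+1}\rho}\big).$$
The first bracket is $O(\rho)$. The $k$-th term of the sum is $O(2^k\rho)$, depends only on the path after time $s+2^k\rho$, and vanishes if $s+2^k\rho\ge1$. Proposition \ref{OSC} gives, uniformly in $n$ and $s$,
\begin{equation}\label{LIP}
\omega_{U^n_s}(\rho)\lesssim\rho+\sum_{k\ge0}2^k\rho\,2^{-k(1+c)}\lesssim\rho .
\end{equation}

Fix $r=1/N$, and take $n$ so large that $|\sigma^n-\sigma|+|\F^n-\F|\le r^{H+1}$. Let $t=s+r\le1$ and $\bxi\in\cS_s$, and freeze $\sigma,\F$ with reference state $\bxi$. Let $\X$ be a solution starting from $(s,\bxi)$, either for $\sigma,\F$ or for $\sigma^n,\F^n$. By Lemma \ref{PROXY},
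$$\E\int_s^t|V(u,\X_u)-V(u,\bth_u)|\dif u\lesssim r^{1+H}.$$
By \eqref{LIP}, Proposition \ref{STEP} applies to $U^n_t$ with $\nu=\ell=1$. Since $\delta/2\le H$, we get in both cases
$$
\E\Big[\e^{{\rm i}\int_s^tV(u,\X_u)\dif u}\,U^n_t(\Xi_t)\Big]=\e^{{\rm i}\int_s^tV(u,\bth_u)\dif u}\,\E U^n_t(\wt\Xi_t)+O(r^{1+\delta/2}).
$$
For the coefficients $\sigma^n,\F^n$, the left-hand side equals $U^n_s(\bxi)$. Hence, for every solution with coefficients $\sigma,\F$,
\begin{equation}\label{CONS}
\Big|\E\Big[\e^{{\rm i}\int_s^tV(u,\X_u)\dif u}\,U^n_t(\Xi_t)\Big]-U^n_s(\bxi)\Big|\lesssim r^{1+\delta/2}.
\end{equation}

Now let $\X$ be any weak solution starting from $(0,\bxi)$. By the restart property, \eqref{CONS} holds conditionally on $\cF_s$ for $s=0,r,\dots,1-r$. Since $U^n_1=1$, a telescoping sum gives
$$|\E\Phi_0-U^n_0(\bxi)|\lesssim r^{\delta/2}.$$
The number $U^n_0(\bxi)$ does not depend on the solution, and $r$ is arbitrarily small. So all weak solutions give the same value to $\E\Phi_0$. Take $V(u,\x)=\eps^{-1}\sum_j\mathbf 1_{[t_j,t_j+\eps]}(u)f_j(\x)$, with $f_j$ bounded and Lipschitz, and let $\eps\to0$. This identifies the joint law of the variables $f_j(\X_{t_j})$, and hence the law of $\X$.

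It remains to add the drift $b$. Fractional integration is injective on continuous functions, so \eqref{PATH} determines $M$ as a Borel function of $\X$. Thus the law of $(\X,M)$ is unique when $b=0$. By Girsanov's theorem, the laws of solutions with drift $b$ correspond bijectively to those with drift $0$, through the density
$$\exp\Big(\int_0^1(\sigma\sigma^*)^{-1}b\cdot\dif M_u-\frac12\int_0^1|\sigma^{-1}b|^2\dif u\Big).$$
This gives existence and uniqueness in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HK}]
Continuity and (i) were proved in Section \ref{DENS}. We prove (ii), starting with the coefficients $\sigma^n,\F^n$. The base time is $0$.

For $\eps\le t$, let $\Psi=c_0t^Q\varrho_\eps(\X_t-\y)$ and $U=\E^n_{0,\cdot}\Psi$. By Proposition \ref{DIAG}, we can fix $c_0>0$, depending only on $\Theta_T$, so that Proposition \ref{OSC} applies with $t_1=t/2$. Let $G=\exp(-|\T_t^{-1}(\bth_t(\bxi)-\y)|^2/C)$. For $C$ and $n$ large, Section \ref{UP} and Lemma \ref{GRON} give $0\le U(\bxi')\lesssim G$ at all states $\bxi'$ with $\sup_{[0,t]}|\T_t^{-1}(\bxi'-\bxi)|\lesssim1$. For such states, and for perturbations of range $\rho\le4t$ with $|\bz|_\rho\le1$, it follows that
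$$|U(\bxi'+\bz)-U(\bxi')|\lesssim\min\{(\rho/t)^{1+c},G\}.$$
Apply \eqref{CAUCHY} and \eqref{LK} along segments, with $k$ large. We find $c''>0$ such that, for all directions $\varphi$ of range $\rho$ with $[\varphi]_\rho\le1$,
\begin{equation}\label{LOCAL}
|U(\bxi'+\bz)-U(\bxi')|+|\p_\varphi U(\bxi')|\lesssim(\rho/t)^{1+c/2}G^{c''}.
\end{equation}

The shift by $z_2$ is a perturbation of range $\rho=|z_2|^{1/(H+1)}\le t$. By \eqref{LOCAL}, it changes $U$ by $\lesssim(\rho/t)G^{c''}$. For the shift by $z_1\neq0$, let $r=|z_1|^{1/H}\le t$. On $[0,t]$ we have $z_1=\chi_rz_1+\sum\psi_\rho z_1$, where the sum is over $\rho=2^kr\in(r,4t)$. Moreover $[\psi_\rho z_1]_\rho\lesssim(r/\rho)^H$. So this shift changes $U$ by
$$\lesssim G^{c''}\Big(\frac rt+\sum_\rho\Big(\frac r\rho\Big)^H\Big(\frac\rho t\Big)^{1+c/2}\Big)\lesssim G^{c''}\Big(\frac rt\Big)^{H\wedge1}.$$
By Lemma \ref{EXIST} and Theorem \ref{WP}, the approximate solutions converge in law. Letting $n\to\infty$ and then $\eps\to0$ proves (ii).
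\end{proof}

\begin{proof}[Proof of Proposition \ref{SHARP}]
In both cases the relevant component $Y=X^i$ solves
$$Y_t=\int_0^tm_\beta(Y_u)\dif u+Z_t,\qquad Z_t=\frac1{\Gamma(H_i+\frac12)}\int_0^t(t-u)^{H_i-1/2}\dif W_u .$$
Let $a=1/(1-\beta)$, so that $a<H_i$, and choose $\eps\in(0,1)$ with $\eps^\beta\ge2a\eps$. By \eqref{Z1} and the Borel--Cantelli lemma, $Z_t=o(t^a)$ almost surely as $t\to0$. So for some $t_0\in(0,1)$, the event $\{|Z_t|\le\eps t^a\text{ for all }t\le t_0\}$ has probability at least $\frac34$.

On this event, any solution starting from $x>0$ stays above $\eps t^a$ on $[0,t_0]$. Indeed, at a first contact time $t$ we would have
$$Y_t\ge x+(\eps^\beta/a-\eps)t^a>\eps t^a .$$
Letting $x\downarrow0$, the maximal solution from $0$ is positive at time $t_0$ with probability at least $\frac34$. By symmetry, the minimal solution is negative at time $t_0$ with probability at least $\frac34$. Both are adapted to $W$, and their laws differ.
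\end{proof}

\end{document}
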